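# Strategyproof Location of Any Number of Facilities in Any Metric Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized mechanism without payments that locates $k$ facilities in an arbitrary metric space. It is strategyproof in expectation and approximates the optimal social cost within a factor that depends only on $k$. This answers a question of Lu, Sun, Wang and Zhu (2010) for every $k$. Such a guarantee was previously known only for $k\le 2$ and, since August 2026, for $k=3$ on the real line.

## 1. Introduction

Positive results in strategyproof facility location tend to stop at two facilities. Anastasiadis and Deligkas [1], for example, close their study of heterogeneous facilities by asking whether their two-facility mechanisms extend to $k\ge3$. We address this barrier in the basic model of the field, due to Procaccia and Tennenholtz [13].

There are $n$ agents with private locations $x_1,\dots,x_n$ in a metric space $(X,d)$. A *mechanism* maps the reported locations to a random nonempty set $F\subseteq X$ of at most $k$ facilities. Agent $i$ has cost $d(x_i,F)$, her distance to the nearest facility.

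A mechanism is *strategyproof in expectation* if no agent can lower her expected cost by misreporting, whatever the others report. It has *approximation ratio* $\alpha$ if, on every truthful profile,

$$\mathbb E\sum_i d(x_i,F)\le \alpha\cdot \mathrm{OPT},\qquad \mathrm{OPT}=\inf_{|O|\le k}\sum_i d(x_i,O).$$

### Previous results

**One and two facilities.** For $k=1$, choosing a uniformly random report has ratio 2. For $k=2$, Lu, Sun, Wang and Zhu [8] proved that deterministic mechanisms have ratio $\Omega(n)$, and that their randomized Proportional mechanism has ratio 4 in every metric space. Ma and Peng [9] improved this to $11/3$ in Ptolemaic spaces, and Jia [7] to about $3.519$ on the line. Lu et al. showed that the natural extension of their mechanism to three facilities is manipulable. They asked whether a constant ratio is possible for three or more facilities.

**Three facilities on the line.** Aziz, Mackenzie and Suzuki [2] recently obtained ratio 8, and Jia [7] obtained ratio 6. Both mechanisms are defined for all $k$, and both papers show that their mechanism is manipulable for every $k\ge4$.

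**General $k$.** Fotakis and Tzamos proved that for $k\ge3$ no deterministic anonymous strategyproof mechanism has a bounded ratio, even on the line [5]. Their randomized Equal Cost mechanism has ratio at most $n$ on the line [6]. Further guarantees are known when $n=k+1$ [3, 6], and in a different model where a selected agent is forced to use the facility at her report [4].

To our knowledge, the best known ratio for $k\ge4$ on the line was linear in $n$. For $k\ge3$ in general metric spaces, no strategyproof mechanism was known to have a finite ratio for every $n$.

### The new result

**Theorem.** *For every $k\ge2$ and every metric space, there is an anonymous mechanism for $k$ facilities that is strategyproof in expectation and has approximation ratio at most*

$$\alpha_k=32k^3(48k)^k$$

*for every number of agents. It opens facilities only at reported locations, and no agent gains by abstaining.*

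The ratio is independent of both $n$ and the metric space. It is large as a function of $k$, and it does not improve the constants in the special cases above. Given its random numbers, the mechanism uses $n^{O(k)}$ arithmetic operations. The proof is self-contained.

### The idea

Every agent draws a random arrival time. She receives a facility if her distance from earlier arrivals is large compared with her time multiplied by a *price*. The price is a maximum over $k$-element subsets of the reports. Adding a report can therefore only raise the price and close other agents' facilities. It can never open one.

A lie may increase the liar's chance of receiving a facility, but it also puts that facility in the wrong place. We show that the loss exceeds the gain by an explicit surplus. The remaining danger is that a truthful report closes a useful facility that a lie would have spared. The price is designed so that the surplus pays for this.

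Selection by random arrival times draws on Meyerson's online algorithm [11] and on the random shifts of Miller, Peng and Xu [12]. Selection by separated balls of different radii goes back to Mettu and Plaxton [10]. We use no results from these papers.

## 2. The mechanism

Fix $k\ge2$ and put $K=48k$.

A *client* is a pair $a=(x_a,t_a)$ of a location and a time $t_a>0$. Distances between clients are distances between their locations, and $d(a,\varnothing)=\infty$. A *configuration* $A$ is a finite set of clients with distinct times. We write $A_{\le T}=\{a\in A:t_a\le T\}$, and similarly $A_{<T}$.

**Packings.** Let $T,v>0$. A *$(T,v)$-packing* is a set $B$ of $k$ clients together with a bijection

$$e:B\to\{-p,\dots,-1\}\cup\{1,\dots,k-p\}\qquad\text{for some }0\le p\le k$$

that satisfies the two conditions below. We call $e(b)$ the *level* of $b$ and $r_b=\tfrac12 vK^{e(b)}t_b$ its *radius*.

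1. If $e(b)<0$, then $t_b\le T$.
2. For distinct $b,b'\in B$, we have $d(b,b')\ge r_b+r_{b'}$.

A client at a positive level may have any time. A $(T,v)$-packing is also a $(T',v')$-packing whenever $T'\ge T$ and $0<v'\le v$.

**Prices.** The *price* $\lambda_A(T)$ is the largest $v$ for which $A$ contains a $(T,v)$-packing, or $0$ if there is none. The maximum exists because $k\ge2$ and there are finitely many choices of $(B,e)$. For fixed $A$, the price is nondecreasing in $T$ and changes only at the times of clients.

**Elimination.** A client $a\in A$ is *eliminated at $T$* if $0<T<t_a$ and

$$d(a,A_{\le T})\le\lambda_A(T)\,(2t_a-T).\tag{1}$$

It *survives* if it is not eliminated at any $T$. Let $S(A)$ be the set of survivors. Eliminated clients are not deleted from $A$ when (1) is evaluated. The earliest client always survives.

> **Mechanism.** Given reports $x_1,\dots,x_n$, draw $t_1,\dots,t_n$ independently and uniformly from $(0,1)$. Let $A=\{(x_i,t_i):1\le i\le n\}$. Open a facility at the location of every client in $S(A)$.

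The times are distinct almost surely, and the rule is anonymous. In (1) it suffices to test times $T$ of clients, since lowering $T$ to the latest client time not exceeding it preserves the inequality. Enumerating all pairs $(B,e)$ gives the stated running time.

## 3. Deterministic properties

**Lemma 1 (feasibility).** *Every configuration has at most $k$ survivors.*

*Proof.* Suppose $b_0,\dots,b_k$ survive, with times $t_0<\dots<t_k$. For $1\le l\le k$ put $h_l=d(b_l,\{b_0,\dots,b_{l-1}\})$. Since $b_l$ survives, $h_l>0$. Let

$$\gamma=\min_{1\le l\le k}\frac{h_l}{K^lt_l},$$

let $p$ attain the minimum, and put $v=\gamma K^p$.

For $l\ne p$, give $b_l$ level $l-p$. Its radius is $\frac12\gamma K^lt_l$. For $l'<l$, the radii of $b_{l'}$ and $b_l$ sum to at most $\gamma K^lt_l\le h_l\le d(b_{l'},b_l)$. So these $k$ clients form a $(T,v)$-packing with $T=t_{p-1}$. But then

$$d(b_p,A_{\le T})\le h_p=vt_p\le\lambda_A(T)(2t_p-T),$$

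so $b_p$ is eliminated, a contradiction. ∎

**Lemma 2 (substitution).** *Let $b$ have positive level in a $(T,v)$-packing, and let $a$ be any client.*

*(i) If $d(a,b)\le\frac12Kv(t_b-t_a)$, then replacing $b$ by $a$ gives a $(T,v)$-packing.*

*(ii) If $t_a\le T$ and $d(a,b)+vt_a\le r_b$, then replacing $b$ by $a$ and reassigning levels gives a $(T,v)$-packing with fewer positive levels.*

*Proof.* In (i), give $a$ the level of $b$. In (ii), give $a$ the level $-p-1$, where $p$ is the number of negative levels, and lower every level above $e(b)$ by one.

In both cases condition 1 holds, $d(a,b)+r_a\le r_b$, and no other radius increases. Every other member $b'$ therefore satisfies

$$d(a,b')\ge d(b,b')-d(a,b)\ge r_a+r_{b'}>0.$$

This gives condition 2 and shows that $a$ is distinct from the other members. ∎

**Lemma 3 (adding a client).** *Let $A'=A\cup\{b\}$ be a configuration, with $b\notin A$.*

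*(a) We have $\lambda_{A'}\ge\lambda_A$ and $S(A')\subseteq S(A)\cup\{b\}$.*

*(b) If $T<t_b$ and $d(b,A_{\le T})\le2\lambda_{A'}(T)t_b$, then $\lambda_{A'}(T)=\lambda_A(T)$.*

*(c) The client $b$ is eliminated in $A'$ if and only if $d(b,A_{\le T})\le\lambda_A(T)(2t_b-T)$ for some $T<t_b$.*

*Proof.* (a) Every packing in $A$ lies in $A'$. Adding $b$ can thus only increase the right side of (1), and it can only decrease the left side.

(b) Put $w=\lambda_{A'}(T)$. We may assume $w>0$. Take a $(T,w)$-packing in $A'$. If it omits $b$, we are done. Otherwise $b$ has positive level, because $t_b>T$. A client $a\in A_{\le T}$ nearest to $b$ satisfies

$$d(a,b)+wt_a\le3wt_b\le r_b.$$

Lemma 2(ii) now gives a $(T,w)$-packing in $A$.

(c) This follows from (a) and (b), since $A'_{\le T}=A_{\le T}$ for $T<t_b$. ∎

The next lemma shows that once an eliminated client has arrived, the price is much higher than was needed to eliminate it.

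**Lemma 4 (the price after an elimination).** *Let $a$ be eliminated in $A$, and suppose $h=d(a,A_{<t_a})>0$. Put $s=h/(2t_a)$. For some $T<t_a$ there is a $(T,s)$-packing $B\subseteq A\setminus\{a\}$ with*

$$d(a,b)\ge\frac{r_b+h}{4}\qquad\text{for all }b\in B.\tag{2}$$

*Moreover, $\lambda_A(t_a)\ge Kh/(8t_a)$.*

*Proof.* Let $T$ be the last client time before $t_a$. Choose $j\in A_{\le T}$ with $d(a,j)=h$. Since $a$ is eliminated, $h\le2\lambda_A(T)t_a$, so $A$ contains a $(T,s)$-packing. Let $B$ be one with the fewest positive levels.

First, every $b\in B$ satisfies

$$d(a,b)\ge r_b-2h.\tag{3}$$

If $e(b)<0$, this holds because $r_b\le h$. If $e(b)>0$, minimality and Lemma 2(ii) give $d(j,b)>r_b-st_j\ge r_b-h$, and the triangle inequality gives (3).

Second, every $b\in B$ satisfies $d(a,b)\ge h$. If $t_b<t_a$, this follows from the definition of $h$. If $t_b\ge t_a$, then $e(b)>0$, so $r_b\ge Kh/4\ge3h$, and we apply (3).

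In particular $a\notin B$. Adding three times the second inequality to (3) proves (2).

For the last assertion, remove from $B$ the member of level $1$, or the member of level $-k$ if all levels are negative. Lower each remaining level by one, and add $a$ at level $-1$. The levels again have the required form, and all members at negative levels have time at most $t_a$.

With parameter $v=Ks/4$, each old member has new radius $r_b/4$, and $a$ has radius $h/16$. By (2), this is a $(t_a,Ks/4)$-packing. ∎

**Lemma 5 (short chains).** *Let $\eta\ge0$. Suppose that every eliminated client of $A_{\le T}$ is within $\eta$ of an earlier client, and that among any $k+1$ clients of $A_{\le T}$ some two are within $\eta$. Then every client of $A_{\le T}$ is within $2k\eta$ of $S(A)_{\le T}$.*

*Proof.* Join two clients of $A_{\le T}$ if their distance is at most $\eta$. By the first hypothesis, every client has a path to a survivor. Take a shortest such path $a_0,a_1,\dots$. If it had at least $2k$ edges, then $a_0,a_2,\dots,a_{2k}$ would be pairwise nonadjacent, contradicting the second hypothesis. ∎

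**Lemma 6 (coverage).** *Every $a\in A_{\le T}$ satisfies*

$$d\big(a,S(A)_{\le T}\big)\le\tfrac13\lambda_A(T)\,T.$$

*Proof.* Put $\eta=8\lambda_A(T)T/K$. By Lemma 4 and monotonicity of the price, every eliminated client of $A_{\le T}$ is within $\eta$ of an earlier client.

Suppose $k$ clients of $A_{\le T}$ were pairwise more than $\eta$ apart. Give them the levels $-k,\dots,-1$. With parameter $v$, any two radii sum to at most $vT/K$. These clients would thus form a $(T,v)$-packing for some $v>\lambda_A(T)$, which is impossible.

Lemma 5 applies, and $2k\eta=\lambda_A(T)T/3$. ∎

## 4. Strategyproofness

Fix an agent with true location $x$. Fix the reports and times of all other agents, which form a configuration $A$. Write $S=S(A)$ and $\lambda=\lambda_A$. We show that truthful reporting is optimal in expectation over the agent's own time alone. We ignore the finitely many times already used in $A$.

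For a report $z$ and a time $t$, put

$$A^{z,t}=A\cup\{(z,t)\},\qquad C_z(t)=d\big(x,S(A^{z,t})\big).$$

Fix a misreport $y$ and put $\delta=d(x,y)$. We must prove

$$\int_0^1C_x(t)\,dt\le\int_0^1C_y(t)\,dt.\tag{4}$$

### Step 1. The truthful threshold

By Lemma 3(c), the set of times $t$ for which $(x,t)$ is eliminated is upward closed. Let $\tau$ be its infimum, with $\tau=\infty$ if it is empty. Then $C_x(t)=0$ for $t<\tau$, so we may assume $\tau<1$.

Only the finitely many client times need to be tested in Lemma 3(c). Hence there are $T\in(0,\tau]$ and $j\in A_{\le T}$ such that

$$d(x,j)\le v(2\tau-T),\qquad\text{where }v=\lambda(T).\tag{5}$$

The symbols $T$, $j$ and $v$ are fixed for the rest of this section.

For $t>\tau$, Lemma 3(b) gives $\lambda_{A^{x,t}}(T)=v$. Applying Lemma 6 to $j$ in $A^{x,t}$, we obtain

$$C_x(t)\le c:=2v\left(\tau-\frac T3\right)\qquad(t>\tau).\tag{6}$$

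If $v=0$, this proves (4). Assume $v>0$. We record two consequences of (5).

**(F1)** If $t>\tau+\delta/(2v)$, then $(y,t)$ is eliminated in $A^{y,t}$. Indeed, $d(y,j)\le v(2t-T)$.

**(F2)** Every $u\in S$ has $t_u\le\tau+d(x,u)/(2v)$. This is clear if $t_u\le T$. Otherwise, survival of $u$ gives $d(u,j)>v(2t_u-T)$, and subtracting (5) gives $d(x,u)>2v(t_u-\tau)$.

### Step 2. Early times give a surplus

Put

$$\rho=d(x,S),\qquad m=\min\{\delta,\rho\},\qquad \sigma=\tau+\frac m{2v}.$$

By Lemma 3(a), $C_y(t)\ge m$ for every $t$. For $t>\tau$ the same lemma gives $C_x(t)\ge\rho$, so $c\ge m$. Using (6),

$$\int_0^{\min\{\sigma,1\}}(C_y-C_x)\,dt\ \ge\ \tau m-\frac m{2v}(c-m)\ =\ \frac{mT}3+\frac{m^2}{2v}.\tag{7}$$

If $\sigma\ge1$, we are done. Assume $\sigma<1$. We will show that the lie gains at most the right side of (7) on $(\sigma,1)$. The first term will pay for survivors earlier than the agent, and the second for survivors later than her.

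### Step 3. Eliminations of earlier clients are stable

**Claim.** *Let $t>\tau$, and let $u\in S$ satisfy $t_u<t$ and $d(u,S(A^{x,t}))\ge g>0$. Let $a$ be a client, possibly in $A$, such that $A\cup\{a\}$ is a configuration and*

$$d(x,a)\le m,\qquad t_a\le t-\frac{8Tm}{Kg}.$$

*Then $u$ is eliminated in $A\cup\{a\}$.*

*Proof.* The client $u$ is eliminated in $A^{x,t}$ at some $T'<t_u$. Put $w=\lambda_{A^{x,t}}(T')$. Since $T'<t$,

$$d(u,A_{\le T'})\le w(2t_u-T').\tag{8}$$

As $u$ survives in $A$, we have $w>\lambda(T')$. Choose a $(T',w)$-packing $B$ in $A^{x,t}$. It must contain $(x,t)$, and this client has positive level because $t>T'$.

By (8) and Lemma 6 in $A^{x,t}$,

$$g\le w(2t_u-T')+\tfrac13wT'\le2wt_u.\tag{9}$$

We next show that $t_u\le2T$. Suppose instead that $t_u>2T$. If $T'\ge T$, then $w\ge v$. If $T'<T$, then survival of $u$ in $A$ and (8) give

$$vt_u<d(u,A_{\le T})\le d(u,A_{\le T'})\le2wt_u.$$

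In both cases $v\le2w$. Since $t_j\le T<t/2$, (5) yields

$$d(x,j)\le2vt\le4wt\le\tfrac12Kw(t-t_j).$$

By Lemma 2(i), we may replace $(x,t)$ by $j$ in $B$. This gives a $(T',w)$-packing in $A$, contradicting $w>\lambda(T')$.

Thus $t_u\le2T$, and (9) gives $w\ge g/(4T)$. Consequently

$$\tfrac12Kw(t-t_a)\ge m\ge d(x,a).$$

By Lemma 2(i), we may replace $(x,t)$ by $a$ in $B$. So $\lambda_{A\cup\{a\}}(T')\ge w$, and (8) shows that $u$ is eliminated in $A\cup\{a\}$. ∎

### Step 4. The gain from earlier survivors

Call the lie *far* if $\delta\ge\rho$ and *near* if $\delta<\rho$. For $t\in(\sigma,1)$ define

$$G(t)=\begin{cases}\rho&\text{if the lie is far},\\ d\big(x,S(A^{y,t})_{<t}\big)&\text{if the lie is near}.\end{cases}$$

We prove that

$$\int_\sigma^1(C_x-G)\,dt\le\frac{mT}6.\tag{10}$$

Let $\rho=\rho_1<\dots<\rho_l$ be the distinct values of $d(x,u)$ for $u\in S$. By Lemma 1, $l\le k$. For $t>\sigma$, the client $(x,t)$ is eliminated, and the earliest client of $A$ precedes $t$ and survives under either report. By Lemma 3(a), both $C_x(t)$ and $G(t)$ therefore lie in $\{\rho_1,\dots,\rho_l\}$.

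For $1\le i<l$ put

$$g_i=\rho_{i+1}-\rho_i,\qquad \Delta_i=\frac{8Tm}{Kg_i},$$

$$P_i=\{t\in(\sigma,1):C_x(t)>\rho_i\},\qquad Q_i=\{t\in(\sigma,1):G(t)>\rho_i\}.$$

Writing $|\cdot|$ for Lebesgue measure, we claim that

$$|P_i|-|Q_i|\le\Delta_i.\tag{11}$$

Consider $t\in P_i$ with $t':=t-\Delta_i>\sigma$. Then $C_x(t)\ge\rho_{i+1}$. So every $u\in S$ with $d(x,u)\le\rho_i$ satisfies $d(u,S(A^{x,t}))\ge g_i$.

*Far lie.* Choose $u\in S$ with $d(x,u)=\rho=m$. By (F2), $t_u\le\sigma<t'$. The Claim with $a=u$ says that $u$ is eliminated in $A$, a contradiction. Hence no such $t$ exists, and $|P_i|\le\Delta_i$.

*Near lie.* Here $d(x,y)=m$. Apply the Claim with $a=(y,t')$ to each $u\in S_{<t'}$ with $d(x,u)\le\rho_i$. All these clients are eliminated in $A^{y,t'}$, so $G(t')>\rho_i$. Thus translation by $-\Delta_i$ maps $P_i\cap(\sigma+\Delta_i,1)$ into $Q_i$, apart from finitely many points.

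This proves (11) in both cases. Summing over $i$ gives (10):

$$\int_\sigma^1(C_x-G)\,dt=\sum_{i<l}g_i\big(|P_i|-|Q_i|\big)\le k\cdot\frac{8Tm}K=\frac{mT}6.$$

### Step 5. The gain from later survivors

We prove that

$$\int_\sigma^1(G-C_y)\,dt\le\frac{m^2}{2v}.\tag{12}$$

For a far lie this is immediate, since $C_y\ge m=\rho=G$. Let the lie be near, so that $m=\delta$.

Suppose $t\in(\sigma,1)$ and $C_y(t)<G(t)$. By (F1), $(y,t)$ is eliminated. Hence $C_y(t)=d(x,u)$ for some $u\in S$ that has $t_u>t$ and survives in $A^{y,t}$.

Put $w=\lambda_{A^{y,t}}(t)$. Since $u$ is not eliminated at $t$,

$$d(u,y)>w(2t_u-t)\ge wt.$$

By Lemma 6, $y$ is within $wt/3$ of a survivor of $A^{y,t}$ with time at most $t$. That survivor is not $(y,t)$, so its time is less than $t$. Therefore

$$G(t)\le\delta+\frac{wt}3\le\delta+\frac{d(u,y)}3\le\delta+\frac{\delta+G(t)}3,$$

which gives $G(t)\le2\delta$.

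Since $C_y(t)\ge\delta$, it follows that $G(t)-C_y(t)\le\delta$. Also $d(x,u)\le2\delta$, so (F2) gives

$$t<t_u\le\tau+\frac\delta v=\sigma+\frac\delta{2v}.$$

The integrand in (12) is thus at most $\delta$, and it is positive only within an interval of length $\delta/(2v)$. This proves (12).

### Conclusion

Combining (7), (10) and (12),

$$\int_0^1(C_y-C_x)\,dt\ge\frac{mT}3+\frac{m^2}{2v}-\frac{mT}6-\frac{m^2}{2v}\ge0.$$

This is (4). Averaging over the other agents' times proves strategyproofness in expectation.

If the agent abstains, her cost is $\rho$. The argument for a far lie used only $m=\rho$ and $C_y\ge\rho$. It therefore also proves $\int_0^1C_x\,dt\le\rho$, so abstaining does not help. ∎

## 5. The approximation ratio

Let $A$ now be the configuration of all $n$ truthful agents, and identify each agent with her client. Fix a nonempty set $O$ of at most $k$ points. Partition the agents into clusters by assigning each to a nearest point of $O$, called her center. Put

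$$d_i=d(x_i,O),\qquad D=\sum_i d_i,\qquad \omega=\max_i\frac{d_i}{t_i}.$$

Among any $k+1$ clients, two lie in the same cluster, and such a pair satisfies

$$d(a,b)\le\omega(t_a+t_b).\tag{13}$$

### A bound for fixed times

Let $a$ be eliminated, with $h=d(a,A_{<t_a})>0$. Take $s=h/(2t_a)$ and $B$ from Lemma 4. Every radius satisfies $r_b\ge\frac12sK^{-k}t_b$. By the packing condition and (2), any two distinct clients $b,b'$ of $B\cup\{a\}$ satisfy

$$d(b,b')\ge\tfrac18sK^{-k}(t_b+t_{b'}).$$

This set has $k+1$ members, so (13) gives $s\le8K^k\omega$. Equivalently, $h\le16K^k\omega t_a$.

Together with (13), this shows that Lemma 5 applies at every time $T$ with $\eta=16K^k\omega T$. Hence every client $a$ satisfies

$$d\big(a,S(A)_{\le t_a}\big)\le\Gamma\omega t_a,\qquad\text{where }\Gamma=32kK^k.\tag{14}$$

### Taking expectations

Fix a nonempty cluster $C$ with center $o$, and put $t_C=\min_{i\in C}t_i$. For every agent $i$ and every $\beta\ge0$,

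$$\Pr[t_i\le\beta t_C]\le\frac\beta{|C|}.\tag{15}$$

To see this, choose $|C|-1$ members of $C$ other than $i$. Let $M$ be their minimum time, with $M=1$ if there are none. Then $t_C\le M$, the variable $M$ is independent of $t_i$, and $\mathbb EM=1/|C|$.

Apply (14) to the earliest member of $C$. We obtain a survivor $u$ with $t_u\le t_C$ within distance $\Gamma\omega t_C$ of that member. Let $o'$ be the center of $u$. Both agents are within $\omega t_C$ of their centers, so

$$d(o,o')\le(\Gamma+2)\,\omega t_C.\tag{16}$$

Serving all of $C$ from $u$ gives

$$\sum_{i\in C}d(x_i,F)\le\sum_{i\in C}d_i+|C|\,d(o,o')+|C|\,d_u.\tag{17}$$

For the last term, $t_u\le t_C$ and (15) give

$$\mathbb E\big[|C|\,d_u\big]\le|C|\sum_i d_i\Pr[t_i\le t_C]\le D.$$

For the middle term, fix $q\in O\setminus\{o\}$. If $o'=q$, then (16) and the definition of $\omega$ show that some agent $i$ satisfies

$$t_i\le\frac{(\Gamma+2)d_i}{d(o,q)}\,t_C.$$

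By (15) and a union bound,

$$\Pr[o'=q]\le\frac{(\Gamma+2)D}{|C|\,d(o,q)}.$$

Multiplying by $|C|\,d(o,q)$ and summing over $q$ gives

$$\mathbb E\big[|C|\,d(o,o')\big]\le(k-1)(\Gamma+2)D.$$

Finally, sum (17) over the at most $k$ clusters:

$$\mathbb E\sum_i d(x_i,F)\le\big(1+k+k(k-1)(\Gamma+2)\big)D\le k^2\Gamma D=\alpha_kD.$$

Taking the infimum over $O$ proves the ratio. Together with Lemma 1 and Section 4, this completes the proof of the Theorem. ∎

## 6. Consequences and open problems

**Corollary 1 (concave costs).** *Let every agent have cost $f(d(x_i,F))$, where $f$ is a known nondecreasing concave function with $f(0)=0$ and $f(r)>0$ for $r>0$. In every metric space there is a mechanism that is strategyproof in expectation and has ratio $\alpha_k$.*

*Proof.* The function $f\circ d$ is a metric, and $f$ commutes with the minimum over facilities. Apply the Theorem to this metric. ∎

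For this model, the social-cost guarantee of Equal Cost [6] is $n$, on the line.

**Corollary 2 (heterogeneous facilities).** *Suppose there are several facility types, with $k_j$ copies of type $j$. Each agent privately knows her location and the set of types she needs. Her cost is the sum, over those types, of her distance to the nearest copy. In every metric space there is a mechanism that is strategyproof in expectation and has social-cost ratio $\max_j\alpha_{k_j}$, where $\alpha_1=2$.*

*Proof.* Treat each type separately, using only the agents who request it. Use our mechanism if $k_j\ge2$ and a uniformly random report if $k_j=1$. Place unrequested types arbitrarily. For a type she needs, an agent gains neither by misreporting her location nor by abstaining. The other types do not affect her cost. Both the social cost and the optimum are sums over types. ∎

This corollary concerns total cost. It does not change the bounds of [1] for egalitarian utility.

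The main remaining question is the dependence on $k$. Our bound is $k^{O(k)}$, and we do not know whether a polynomial bound, or even an absolute constant, is possible. We also leave open whether a ratio independent of $n$ can be achieved in time polynomial in both $n$ and $k$.
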